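\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newtheorem{lemma}{Lemma}[section]
\newenvironment{pf}{\par\noindent{\bf Proof:} }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\large\bf Domains of attraction of the pulsating fronts\\ for monostable reaction-diffusion equations.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $u$ solve a periodic monostable reaction-advection-diffusion equation on the line or on a cylinder, with a front-like initial datum $u_0$. No KPP condition is assumed. We prove that $u$ converges in shape to the front of minimal speed $c^*$, whether this front is pulled or pushed, if and only if
\[\limsup_{R\to\infty}\frac1R\ln\int_{x_1>R}u_0(x)\,dx\le-\lambda_{c^*},\]
where $\lambda_c$ is the smallest root of the linear dispersion relation at speed $c$. It converges to the front of speed $c>c^*$ if and only if the same quantity has the limit $-\lambda_c$.
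\end{abstract}

\section{Introduction}

Let $\Omega=\R\times(\R/\mathbb Z)^{d-1}$ with $d\ge1$. We write $x_1$ for the first coordinate of $x\in\Omega$ and $\mathbf e=(1,0,\dots,0)$. A function on $\Omega$ is called periodic if it is invariant under the translation by $\mathbf e$. Consider the equation
\begin{equation}\label{eq}
\partial_tu=Lu+f(x,u),\qquad Lu:={\rm div}(A(x)\nabla u)+q(x)\cdot\nabla u,
\end{equation}
with a measurable initial datum $u_0:\Omega\to[0,1]$. The fields $A$ and $q$ are smooth and periodic, $A$ is symmetric and positive definite, and $q$ has zero divergence and zero mean. The reaction $f\in C^{1,\alpha}(\Omega\times[0,1])$, $0<\alpha<1$, is periodic in $x$ and monostable, that is
\[
f(x,0)=f(x,1)=0,\qquad f(x,u)>0\ \hbox{ for }0<u<1,\qquad r(x):=f_u(x,0)>0>f_u(x,1).
\]
We do not assume the KPP condition $f(x,u)\le r(x)u$.

For $c>0$, a function $w$ on $\R\times\Omega$ is said to be $c$-periodic if $w(t+1/c,x+\mathbf e)=w(t,x)$. A (pulsating) {\bf front} of speed $c$ is a $c$-periodic solution $0<U<1$ of (\ref{eq}) which tends to $1$ as $\xi:=x_1-ct\to-\infty$ and to $0$ as $\xi\to+\infty$. For a homogeneous equation these are the usual travelling waves. There is $c^*>0$ such that fronts exist exactly for $c\ge c^*$ (see \cite{BH}), and we fix a front $U_c$ for each such $c$.

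For $\lambda\in\R$ let $k(\lambda)$ be the unique number for which the problem
\[
(L+r)\big(e^{-\lambda x_1}\varphi_\lambda\big)=k(\lambda)\,e^{-\lambda x_1}\varphi_\lambda
\]
has a positive periodic solution $\varphi_\lambda$. One has $c^*\ge c_{\rm lin}:=\min_{\lambda>0}k(\lambda)/\lambda$ (see \cite{Ha}). The minimal front is called pushed when $c^*>c_{\rm lin}$, and otherwise it is pulled or, in a borderline case, pushmi-pullyu. For $c\ge c^*$ we set
\[
\lambda_c:=\min\{\lambda>0:k(\lambda)=c\lambda\}.
\]

The domain of attraction of $U_c$ is the set of data $u_0$ for which there is a function $m$ with
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\in\Omega}|u(t,x)-U_c(m(t),x)|=0.
\end{equation}
We call $u_0$ {\bf front-like} if $\liminf_{R\to-\infty}\int_{R<x_1<R+\ell}u_0\,dx>0$ for some $\ell>0$. The next theorem determines all the domains of attraction.

\medskip
\noindent{\bf Theorem}\hfill\break
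{\it Let $c\ge c^*$. The following statements are equivalent.
\begin{description}
\item[(A)] $u_0$ belongs to the domain of attraction of $U_c$.
\item[(B)] For every $\delta>0$, as $t\to\infty$, $u(t,x)\to1$ uniformly on $\{x_1\le(c-\delta)t\}$ and $u(t,x)\to0$ uniformly on $\{x_1\ge(c+\delta)t\}$.
\item[(C)] $u_0$ is front-like and
\[
\lim_{R\to\infty}\frac1R\ln\int_{x_1>R}u_0\,dx=-\lambda_c\quad\hbox{if }c>c^*,
\]
\[
\limsup_{R\to\infty}\frac1R\ln\int_{x_1>R}u_0\,dx\le-\lambda_{c^*}\quad\hbox{if }c=c^*.
\]
\end{description}}

Thus a solution which has a speed also has a limiting shape. For a pushed front the threshold is not the decay rate of the front itself. For example, if $\partial_tu=\partial_{xx}u+u(1-u)(1+\nu u)$ with $\nu>2$, the minimal front decays at rate $\sqrt{\nu/2}$ (see \cite{HaR}), while $\lambda_{c^*}=\sqrt{2/\nu}$, and the data decaying exactly at the latter rate are attracted. The shift in (\ref{conv}) satisfies $m(t)/t\to1$. We do not study its lower order terms.

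The closest earlier result is that of M. Bramson \cite{Br}. He proved the equivalence of (A) and (C) for the homogeneous equation on the line when $f'(u)\le f'(0)$, without requiring $f'(1)<0$. An analytic proof in the KPP case was given by K.-S. Lau \cite{La}. Recently J. Berestycki, S. Penington and O. Tough \cite{BPT} found the domains of attraction, among monotone data, for a free boundary problem of KPP type. By an explicit transformation they also treated the minimal wave of a family of free boundary problems with a pulled to pushed transition. They point out that, to their knowledge, necessary and sufficient conditions had not been established in the pushmi-pullyu or pushed regimes even for classical monostable equations. Our theorem gives these conditions for the convergence to a front, and it does so also in periodic media and in cylinders.

Outside Bramson's setting, the results known to us for (\ref{eq}) give sufficient conditions. K. Uchiyama \cite{Uc} treated homogeneous monostable equations on the line for data whose tail vanishes or is regularly varying as a function of $e^x$. Pushed fronts are known to attract data which are close to $1$ on the left and are $O(e^{-\mu x_1})$ for some $\mu>\lambda_{c^*}$ (see \cite{Ro}, \cite{Roq}, and \cite{Gu} for periodic media). In periodic media convergence is also known for data with the same tail as a front \cite{HR} and, under the KPP condition, for data trapped between two shifts of a front \cite{BMR}. When $d=1$ it is known for Heaviside data \cite{DGM} and, under the KPP condition, for rapidly decaying data \cite{Gi}, \cite{HNRR}.

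Many of the one-dimensional proofs, starting with \cite{KPP}, rest on the fact that two solutions which cross once cannot cross more often later. This is not available when $d\ge2$. We replace it by a coarse version, in which crossings are only detected up to a time shift $H$ that depends on the equation alone. Section 2 collects the known results that we use. Section 3 contains the proof of the Theorem, which is preceded by the lemmas it needs.

\section{Some facts about the equation and its fronts}

We extend $f$ by $0$ for $u\notin[0,1]$ and denote by $\Lambda$ its Lipschitz constant in $u$. We fix $\gamma>0$ and $\eta\in(0,1/2)$ such that $f_u\le-\gamma$ on $\Omega\times[1-\eta,1]$. One more smallness condition on $\eta$ will appear in Lemma \ref{lH}. The word solution, without qualification, means a solution of (\ref{eq}) with values in $[0,1]$, defined at least for $t\ge0$. It is entire if it is defined for all $t\in\R$. We write $w^s(t,x):=w(t+s,x)$. The sets $\{j\le x_1<j+1\}$, $j\in\mathbb Z$, are called cells, and $M(y)$ is the integral of $u_0$ over the cell containing $y$. The letter $C$ denotes constants which may change from line to line.

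Let $p(t,x,y)$ be the fundamental solution of $\partial_t-L-r$. By comparison, the ratio of $u(t,x)$ to $\int p(t,x,y)u_0(y)dy$ lies between $e^{-\Lambda t}$ and $e^{\Lambda t}$. We shall use the Gaussian bounds
\begin{equation}\label{gauss}
C^{-1}e^{-C|x_1-y_1|^2}\le p(1,x,y)\le Ce^{-|x_1-y_1|^2/C},
\end{equation}
and Harnack's inequality (see \cite{Ar} for both). The latter says that if $w\ge0$ and $|\partial_tw-Lw|\le\Lambda w$ for positive times, then
\begin{equation}\label{har}
w(t+s,x)\ge e^{-Cs-C|x_1-y_1|^2/s}\,w(t,y)\qquad(t,s\ge1).
\end{equation}
It applies to $u$, to $1-u$ and to the difference of two ordered solutions. If $w$ is $c$-periodic, (\ref{har}) can be used in both directions of time, which gives
\begin{equation}\label{har2}
w(t,x)\le Ce^{C|\xi-\xi'|}\,w(t',x'),\qquad\xi=x_1-ct,\quad\xi'=x_1'-ct',
\end{equation}
uniformly for $c$ in compact subsets of $(0,\infty)$.

The function $k$ is analytic and convex \cite{Ha}, and $k(0)>0$. The lower bound in (\ref{gauss}) gives $k(\lambda)/|\lambda|\to\infty$ as $|\lambda|\to\infty$. Hence $k'$ is an increasing bijection of $\R$, and $I(v):=\sup_\mu(\mu v-k(\mu))$ is $C^1$ and strictly convex, with
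\[
I(k'(\mu))=\mu k'(\mu)-k(\mu),\qquad I'(k'(\mu))=\mu,\qquad I\ge-k(0).
\]
Also, $\lambda_c$ is continuous and strictly decreasing in $c$, and $k'(\lambda_c)\le c$, with strict inequality if $c>c^*$. Comparing $p(\cdot,\cdot,y)$ with a multiple of $e^{k(\mu)t-\mu x_1}\varphi_\mu$ from time $1$ on, we get
\begin{equation}\label{cher}
p(t,x,y)\le Ce^{k(\mu)t-\mu(x_1-y_1)}\qquad(t\ge1),
\end{equation}
locally uniformly in $\mu$. The objects obtained by replacing $r$ with $0$ are denoted by $p_0,k_0,\varphi^0_\mu,I_0$. The assumptions on $q$ give $k_0(0)=k_0'(0)=0$, so that $I_0(0)=0$.

F. Hamel \cite{Ha} proved, without the KPP condition, that every front satisfies $\partial_tU>0$, and that every front of speed $c>c^*$ satisfies
\begin{equation}\label{tail}
\ln U(t,x)\sim-\lambda_c\,\xi\qquad\hbox{uniformly as }\xi\to+\infty.
\end{equation}

For $0<\varepsilon\le1/2$ the extended $f$ is a reaction of ignition type on $[-\varepsilon,1]$. By \cite{BH}, Theorem 1.13, there are $c_\varepsilon>0$ and a $c_\varepsilon$-periodic function $-\varepsilon<W_\varepsilon<1$ which solves (\ref{eq}), increases with $t$, and tends to $1$ and to $-\varepsilon$ as $x_1-c_\varepsilon t$ tends to $-\infty$ and to $+\infty$. We call its time shifts {\bf ignition fronts}. Applying (\ref{har2}) to $(W_\varepsilon^s-W_\varepsilon)/s$ with $s\downarrow0$ shows that $\partial_tW_\varepsilon>0$.

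Finally we recall the comparison principle near the stable state. Let $a,b$ be solutions or ignition fronts, and let ${\cal R}=\{t_0\le t\le t_1,\ x_1\le\ell(t)\}$, where $\ell$ is affine or identically $+\infty$. If $b\ge\min(a,1-\eta)$ on $\cal R$ and $b\ge a$ on the lateral boundary $x_1=\ell(t)$, then
\begin{equation}\label{damp}
a\le b+e^{-\gamma(t-t_0)}\quad\hbox{on }{\cal R}.
\end{equation}
Indeed, where $a>b$ both values lie in $[1-\eta,1]$, so that $(\partial_t-L+\gamma)(a-b)\le0$. When $t_0=-\infty$ the conclusion is $a\le b$.

\section{Proof of the main result}

We begin with a ratio limit theorem for the linearized equation. Statements of this kind are classical, and we give a short proof by a binomial decomposition in the spirit of \cite{KO}.

\begin{lemma}\label{lker}
As $t\to\infty$, uniformly for $v=(x_1-y_1)/t$ in bounded sets,
\[
\ln p(t,x,y)=-tI(v)+o(t),\qquad\frac{p(t,x+\mathbf e,y)}{p(t,x,y)}=e^{-I'(v)}+o(1).
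\]
The same holds for $p_0$ and $I_0$.
\end{lemma}

\begin{pf}
Let $\mu=I'(v)$ and consider the Markov transition density
\[
\hat p(s,x,z):=p(s,x,z)\,e^{\mu(x_1-z_1)-k(\mu)s}\varphi_\mu(z)/\varphi_\mu(x),
\]
which is bounded for $s\ge1$ by (\ref{cher}). Let $\delta\in(0,1)$. Using (\ref{cher}) with exponents close to $\mu$, we see that the mass of $\hat p(s,x,\cdot)$ on $\{z:|x_1-z_1-vs|\le\delta s\}$ tends to $1$. For $s=(1-\delta)t$ and $z$ in this set, (\ref{gauss}) and (\ref{har}) give $\hat p(\delta t,z,y)\ge e^{-C\delta t}$ for large $t$. The semigroup property yields $\hat p(t,x,y)=e^{o(t)}$, which is the first assertion.

Let $P$ be the operator with kernel $\hat p(1,\cdot,\cdot)$, let $Sg(x)=g(x+\mathbf e)$ and $B=(1+S)/2$, and let $\Pi$ average a function over each cell. By (\ref{gauss}), $P=\theta\,\Pi B+(1-\theta)R$ for some $\theta\in(0,1)$ and some Markov operator $R$. All these operators commute with $S$. Hence
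\[
P^n=\sum_{j=0}^n\binom nj\theta^j(1-\theta)^{n-j}B^jR_{n,j}
\]
with Markov operators $R_{n,j}$. Consecutive coefficients of $B^j=2^{-j}\sum_i\binom jiS^i$ have a ratio close to $1$ when $j$ is large and $i/j$ is close to $1/2$, and the other coefficients have an exponentially small sum. So for each $\delta>0$ there are $C,\kappa>0$ with $|SB^jg-B^jg|\le\delta B^jg+Ce^{-\kappa j}\|g\|_\infty$ for all $j$ and $g\ge0$. Therefore
\[
|SP^ng-P^ng|\le\delta P^ng+C(1-\theta+\theta e^{-\kappa})^n\|g\|_\infty.
\]
Take $n=\lfloor t\rfloor-1$ and $g=\hat p(t-n,\cdot,y)$. Since $P^ng(x)=\hat p(t,x,y)=e^{o(t)}$, we obtain $\hat p(t,x+\mathbf e,y)/\hat p(t,x,y)\to1$. All the estimates are locally uniform in $\mu$.
\end{pf}

The next Lemma is an application of the sliding method of \cite{BN}.

\begin{lemma}\label{lslide}\hfill
\begin{description}
\item[(a)] Let $V_1,V_2$ be fronts or ignition fronts with the same speed. If $V_1\le V_2$ on $\{\xi=b\}$, then $V_1\le V_2$ on $\{\xi\le b\}$.
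\item[(b)] $c_{1/2}\le c_\varepsilon<c^*$ for all $\varepsilon\in(0,1/2]$.
\end{description}
\end{lemma}

\begin{pf}
By (\ref{damp}), $V_1\le V_2^s$ on $\{\xi\le b\}$ for large $s$. Let $\sigma\ge0$ be the least nonnegative $s$ with this property, and suppose $\sigma>0$. Then $V_1<V_2^\sigma$ on $\{\xi=b\}$, and so on $\{\xi\le b\}$ by the strong maximum principle. The set $\{\xi\le b,\ V_2\le1-\eta\}$ is compact modulo the periodicity, so $V_1\le V_2^s$ on it for some $s\in(0,\sigma)$. Then (\ref{damp}) extends this inequality to $\{\xi\le b\}$, a contradiction. This proves (a).

If $c_\varepsilon\ge c^*$, there is a front $U$ of speed $c_\varepsilon$. Choose $b$ with $W_\varepsilon<0$ on $\{\xi=b\}$. By (a), $W_\varepsilon\le U^s$ on $\{\xi\le b\}$ for every $s$, which is absurd as $s\to-\infty$.

Suppose now that $c_\varepsilon<c_{1/2}$. Choose $b$ with $W_{1/2}\le-\varepsilon$ for $x_1\ge c_{1/2}t+b$. For large $s$ we have $W_\varepsilon^s\ge1-\eta$ on $\{t\le0,\ x_1\le c_{1/2}t+b\}$. By (\ref{damp}), $W_{1/2}\le W^s_\varepsilon$ for $t\le0$, and hence for all $t$. This is incompatible with $c_\varepsilon<c_{1/2}$.
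\end{pf}

We need a form of the hair-trigger effect of \cite{AW} which is uniform over all solutions and all ignition fronts.

\begin{lemma}\label{lgrow}
For every $\theta\in(0,1/2)$ there is $H_0(\theta)$ with the following property. Let $u$ be an ignition front with parameter $\varepsilon$, or a solution, in which case we put $\varepsilon=0$. Then
\[
u(t+s,x')\ge\min\big(2u(t,x)+\varepsilon,\ 1-\theta\big)\qquad\hbox{for }t\ge1,\ s\ge H_0(\theta),\ |x_1-x_1'|\le1.
\]
\end{lemma}

\begin{pf}
First let $u$ be a solution. Take $\rho>0$ with $f(x,u)\ge\rho u$ for $0\le u\le1/2$. Since $I_0(0)=0$, Lemma \ref{lker} gives $T\ge1$ with $e^{\rho T}p_0(T,x,y)\ge2$ for $|x_1-y_1|\le2$. Suppose that at some time $u\ge b$ on a cell $Q$, where $b\le e^{-\rho T}/2$. The function $be^{\rho s}\int_Qp_0(s,\cdot,y)dy$ is a subsolution for $s\le T$, so after a time $T$ we have $u\ge2b$ on $Q$ and on its two neighbours. Iterating this, and using (\ref{har}) at the beginning and at the end, we find $C_1$ such that
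\[
u(t+s,x')\ge C_1^{-1}\min\big(2^{s/T}u(t,x),1\big)\qquad\hbox{for }s\ge2,\ |x_1-x_1'|\le1+s/T.
\]
This proves the assertion when $u(t,x)\le1/(2C_1)$. Otherwise $u\ge1/C_1$ on the above expanding sets for large $s$. If no $H_0(\theta)$ worked in this case, parabolic compactness would give an entire solution $v\ge1/C_1$ with $v\not\equiv1$. Comparison with the equation $b'=\min_xf(x,b)$ excludes this.

Now let $V=W_\varepsilon+\varepsilon>0$, so that $0\le\partial_tV-LV\le\Lambda V$. By (\ref{har}) and the monotonicity in $t$, it is enough to find $\delta>0$, independent of $\varepsilon$, such that
\[
V(t+1,x)\ge(1+\delta)V(t,x)\qquad\hbox{whenever }W_\varepsilon(t,x)\le1-\theta.
\]
If there is none, we find ignition fronts $W_n=V_n-\varepsilon_n$ and points $x^n$ in a fixed cell, with $W_n(0,x^n)\le1-\theta$ and $V_n(1,x^n)/a_n\to1$, where $a_n:=V_n(0,x^n)$. By Lemma \ref{lslide}(b), (\ref{har2}) holds uniformly for $V_n$ and for $V_n^1-V_n$. So along a subsequence $V_n/a_n$ converges locally uniformly to a function $z$ which does not depend on $t$, and is therefore periodic. Moreover $f(x,W_n)/a_n\to-Lz$ as distributions. Since $f\ge0$ and $Lz$ has zero mean, $Lz=0$. Thus $z\equiv1$ and $f(x,W_n)/a_n\to0$ locally in $L^1$.

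On bounded sets $W_n\le1-\theta/2$ for large $n$, so that $f(x,W_n)\ge W_n^+/C$. As $W_n/a_n=1-\varepsilon_n/a_n+o(1)$, it follows that $a_n\le(1+o(1))\varepsilon_n$. Write $\xi=x_1-c_{\varepsilon_n}t$. Then $V_n\le(1+o(1))\varepsilon_n$ on $\{\xi=0\}$, and by monotonicity in $t$ on $\{\xi\ge0\}$. Consequently
\[
\partial_tV_n-LV_n\le\Lambda W_n^+\le o(1)V_n\qquad\hbox{uniformly on }\{\xi\ge0\}.
\]
For each small $\mu>0$, the function $E_\mu:=e^{-\mu\xi}\varphi^0_\mu$ satisfies $(\partial_t-L)E_\mu\ge\kappa E_\mu$, where $\kappa=\mu c_{1/2}-k_0(\mu)>0$. For large $\xi$, depending on $n$, we have $\partial_tV_n=LV_n$, and $V_n\to0$ as $\xi\to\infty$. So the maximum principle gives $V_n=O(E_{2\mu})$ as $\xi\to\infty$, for each fixed $n$. Hence $V_n/E_\mu$ attains its maximum over $\{\xi\ge0\}$. For large $n$ the two differential inequalities force this maximum to lie on $\{\xi=0\}$. We get $V_n/a_n\le Ce^{-\mu\xi}$ for $\xi\ge0$ with $C$ independent of $n$, which contradicts $z\equiv1$.
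\end{pf}

\begin{lemma}\label{lH}
There are constants $H\ge H_0(\eta)$ and $C_0$ such that every solution satisfies
\[
u(t+H,x')\ge u(t,x)-C_0e^{-\gamma t}\qquad\hbox{for }t\ge1,\ |x_1-x_1'|\le1.
\]
For fronts and ignition fronts this holds for all $t$, without the last term.
\end{lemma}

\begin{pf}
Let $u\not\equiv1$ be a solution or an ignition front. Where $u(t,x)\le1-\eta$, Lemma \ref{lgrow} applies. So we work on the open set ${\cal O}=\{t>1,\ w<\eta\}$, where $w:=1-u>0$. This function solves $\partial_tw=Lw+g(x,w)$ with
\[
g(x,w):=-f(x,1-w)=-a(x)w+O(w^{1+\alpha}),\qquad a\ge\gamma.
\]
For $\theta\in(0,1]$ let $\Phi(w)=\theta(w-Kw^{1+\alpha})$, and suppose that $K\eta^\alpha\le1/2$. Then $\Phi$ is concave and $\theta w/2\le\Phi(w)\le\theta w$ on $[0,\eta]$. On $\cal O$ we have
\[
(\partial_t-L)\Phi(w)-g(x,\Phi(w))\ge\Phi'(w)g(x,w)-g(x,\Phi(w))\ge\theta(\gamma\alpha K-C)w^{1+\alpha},
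\]
where $C$ depends only on $f$. We take $K=C/(\gamma\alpha)$, and $K\eta^\alpha\le1/2$ is the announced condition on $\eta$. Thus $\Phi(w)$ is a supersolution on $\cal O$.

Let $s\ge H_0(\theta\eta/2)$. By Lemma \ref{lgrow}, $w^s\le\theta\eta/2\le\Phi(\eta)$ on the closure of $\cal O$. Since $g_w\le-\gamma$ on $[0,\eta]$, the maximum principle gives
\[
w^s\le\Phi(w)+e^{-\gamma(t-1)}\le\theta w+e^{-\gamma(t-1)}\qquad\hbox{on }{\cal O}.
\]
By (\ref{har}) there is $C_2\ge1$, depending only on the equation, with $w(t+s-1,x')\le C_2w(t+s,x)$. We choose $\theta=1/C_2$ and $H=s-1$ with $s$ large. For fronts and ignition fronts we let the origin of time tend to $-\infty$.
\end{pf}

From now on $H$ is fixed. For two functions $u,w$ we define
\[
D(u,w;t):=\sup_{x_1\le x_1'}\ \min\big\{w(t,x)-u(t+H,x),\ \ u(t,x')-w(t+H,x')\big\}.
\]
The inequality $D(u,w;t)\le0$ means that $u$ cannot lag behind $w$ by more than $H$ at one point, and lead it by more than $H$ at a point further to the right. In this coarse sense $u$ is steeper than $w$. The next Lemma shows that this property propagates. Its proof doubles the space variable, as is done for moduli of continuity in \cite{AC}.

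\begin{lemma}\label{ltwo}
Let each of $u,w$ be a solution or an ignition front. Then for $t\ge\tau\ge1$
\[
D(u,w;t)\le e^{\Lambda(t-\tau)}\max\big\{D(u,w;\tau),\ C_0e^{-\gamma\tau}\big\}.
\]
\end{lemma}

\begin{pf}
Denote the right hand side by $E(t)$, and put $F=w-u^H-E$ and $G=u-w^H-E$. Where $F>0$ we have $\partial_tF\le LF+\Lambda F$, and the same holds for $G$. Hence the bounded continuous function
\[
Z(t,x,x'):=F^+(t,x)\,G^+(t,x'),\qquad t\ge\tau,\quad x_1\le x_1',
\]
satisfies $\partial_tZ\le(L_x+L_{x'})Z+2\Lambda Z$ wherever it is positive. It vanishes at $t=\tau$. It also vanishes when $x_1=x_1'$, because then Lemma \ref{lH} gives
\[
F(t,x)+G(t,x')=[w(t,x)-w(t+H,x')]+[u(t,x')-u(t+H,x)]-2E(t)\le0.
\]
By the maximum principle $Z\equiv0$.
\end{pf}

The following Lemma will identify the limits. Part (a) is known under the KPP condition \cite{HR} and when $c^*>c_{\rm lin}$ \cite{Gu}. Results of the type of (b) appear in \cite{BH2} and \cite{HNRR}. Our proof of (b) follows the Choquet--Deny argument for bounded harmonic functions.

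\begin{lemma}\label{lliou}
Let $U$ be a front of speed $c$.
\begin{description}
\item[(a)] Every front of speed $c$ is a time shift of $U$.
\item[(b)] An entire solution $v$ with $U^{-K}\le v\le U^K$ for some $K$ is a time shift of $U$.
\item[(c)] If $c_n\ge c^*$ and $c_n\to c$, then $U$ is a locally uniform limit of fronts of speeds $c_n$. Moreover $c_\varepsilon\to c^*$ as $\varepsilon\to0$, and if $c=c^*$ then $U$ is a locally uniform limit of ignition fronts.
\end{description}
\end{lemma}

\begin{pf}
(a) By (\ref{har2}), $\partial_tU$ is comparable to $U^H-U$. By Lemma \ref{lgrow} and (\ref{har2}), the latter is comparable to $U$ where $U\le1/4$. Therefore
\begin{equation}\label{logder}
C^{-1}\le\partial_t\ln U\le C\qquad\hbox{on }\{U\le1/4\}.
\end{equation}
Let $V$ be another front of speed $c$, and define the continuous $c$-periodic function $\vartheta$ by $V(t,x)=U(t+\vartheta(t,x),x)$. Let $s_+(b)$ and $s_-(b)$ be the maximum and the minimum of $\vartheta$ on $\{\xi=b\}$. By Lemma \ref{lslide}(a), $s_+$ is nondecreasing and $s_-$ is nonincreasing. Each of $U^{s_\pm(b)}$ equals $V$ at some point of $\{\xi=b\}$, so by (\ref{har2}) both are comparable to $V$ on this set, uniformly in $b$. By (\ref{logder}), $s_+-s_-$ stays bounded as $b\to\infty$, and so $s_\pm$ have finite limits $\sigma_\pm$.

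As $b\to\infty$, the nonnegative function $U^{\sigma_+}-V$ is $o(V)$ at a point of $\{\xi=b\}$ where $\vartheta=s_+(b)$. By (\ref{har2}) it is $o(V)$ on the whole of this set. At a point where $\vartheta=s_-(b)$, this and (\ref{logder}) give $\sigma_+=\sigma_-$. Hence $\vartheta$ is constant.

(b) Let $w(t,x)=v(t\pm1/c,x\pm\mathbf e)$, which satisfies the same bounds as $v$. It suffices to show that $w\ge v$ for both signs, since then $v$ is a front. Let
\[
\sigma:=\inf\{s:w^{s'}\ge v\hbox{ for all }s'\ge s\}\le2K,
\]
and suppose that $\sigma>0$. There are $s_n\to\sigma$, $s_n\ge0$, for which $w^{s_n}\ge v$ fails. By (\ref{damp}) there are points with
\[
w(t_n+s_n,x^n)<\min\{v(t_n,x^n),\,1-\eta\}.
\]
Translate $t_n$ to $0$ and $x^n$, by a multiple of $\mathbf e$, into a fixed cell, and divide $U,v,w$ by $U(t_n,x^n)$. By (\ref{har2}), along a subsequence the resulting functions converge to positive limits $U_\infty,v_\infty,w_\infty$ of at most exponential growth, and the points converge to some $x^*$. The function $h=w_\infty^\sigma-v_\infty\ge0$ satisfies $|\partial_th-Lh|\le\Lambda h$ and $h(0,x^*)=0$. By the strong maximum principle and uniqueness for the Cauchy problem, $h\equiv0$. Thus for every integer $i\ge1$
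\[
0<v_\infty(0,x^*)=v_\infty(-i\sigma\mp i/c,\ x^*\mp i\mathbf e)\le U_\infty(K-i\sigma,x^*).
\]
On the other hand $U(t_n-K,x^n)<1-\eta$, so Lemma \ref{lgrow} gives $U_\infty(-K-jH,x^*)\le2^{-j}U_\infty(-K,x^*)$ for all $j\ge1$. Since $U_\infty$ is nondecreasing in $t$, we reach a contradiction as $i\to\infty$.

(c) Take fronts of speeds $c_n$, or ignition fronts with $\varepsilon_n\to0$, shifted so as to have the value $U(0,0)$ at the origin. Along a subsequence their speeds tend to some $c'>0$ and they converge to a $c'$-periodic entire solution. By Lemma \ref{lgrow} this limit tends to $1$ as $t\to\infty$ and to $0$ as $t\to-\infty$, uniformly on a cell. So it is a front, and $c'\ge c^*$. In the ignition case Lemma \ref{lslide}(b) gives $c'=c^*$. We conclude by (a).
\end{pf}

We turn to the solution $u$ with initial datum $u_0$. In the rest of the paper $c\ge c^*$ is fixed and $\lambda:=\lambda_c$. The next Lemma says that far ahead of the front the equation is linear, in the sense of large deviations (compare \cite{Fr}).

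\begin{lemma}\label{llin}
Assume that for every $\delta>0$
\begin{equation}\label{ahead}
\lim_{t\to\infty}\ \sup_{x_1\ge(c+\delta)t}u(t,x)=0.
\end{equation}
Let $\delta,K>0$. The following estimates hold uniformly as $t\to\infty$.
\begin{description}
\item[(a)] There is $\omega>0$ such that for $\sqrt t\le s-\ell<s\le t$, $\ell\le\omega t$ and $x_1\ge cs+\delta t$,
\[
u(s,x)=e^{o(t)}\int p(\ell,x,y)\,u(s-\ell,y)\,dy+O(e^{-Kt}).
\]
This remains true with the integral restricted to $|x_1-y_1|\le\delta t$. If all the limits (\ref{ahead}) are attained exponentially fast, then $e^{o(t)}$ can be replaced by $1+o(1)$.
\item[(b)] If $\delta t\le y_1\le Kt$, $(c+\delta)t\le x_1\le Kt$ and $M(y)\ge e^{-Kt}$, then
\[
u(t,x)\ge M(y)\exp\Big(-tI\Big(\frac{x_1-y_1}t\Big)-o(t)\Big).
\]
\end{description}
\end{lemma}

\begin{pf}
By the Feynman--Kac formula, $u(s,x)$ and the integral are expectations of $u(s-\ell,X_\ell)$ for the diffusion $X$ generated by $L$ and started at $x$, with the potentials $f(\cdot,u)/u$ and $r$ respectively. For small $\omega$, the paths whose first coordinate moves by more than $\delta t/2$ have probability at most $2e^{-\delta^2t/(C\omega)}$, by the exponential martingale inequality. Their weight is at most $e^{\Lambda\omega t}$, so they contribute $O(e^{-(K+1)t})$ if $\omega$ is small. The other paths only visit points $(s',y)$ with $s'\ge\sqrt t$ and $y_1\ge(c+\delta/2)s'$. There the potentials differ by at most $Cu^\alpha$. This is $o(1)$ in general and $o(1/t)$ in the exponential case, which proves (a).

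For (b), note that $u(\sqrt t,\cdot)\ge e^{-C\sqrt t}M(y)$ on the cell of $y$, by (\ref{gauss}) and (\ref{har}). Apply (a) with $\delta/2$ in place of $\delta$, and with $K+1+\max_{|v|\le K}|I(v)|$ in place of $K$. Cut the segment from $(\sqrt t,y)$ to $(t,x)$ into $N\ge1/\omega$ equal pieces. By (a) and Lemma \ref{lker}, from the cell of one division point to that of the next, the infimum of $u$ is multiplied by at least $\exp(-\frac tNI(\frac{x_1-y_1}t)-o(t))$. The additive errors are negligible by the choice of the constants.
\end{pf}

\begin{lemma}\label{lBC}
(B) implies (C).
\end{lemma}

\begin{pf}
If $u_0$ is not front-like, there are points $x^n$ with $x^n_1\to-\infty$ and $\int_{|y_1-x_1^n|\le n}u_0\,dy\to0$. Then $u(t,x^n)\to0$ for each fixed $t\ge1$, contrary to (B).

Let $0<\mu<\lambda$, and suppose that $M(j\mathbf e)\ge e^{-\mu j}$ for infinitely many $j\ge1$. Put $v=k'(\mu)<c$ and choose $c<c_1<k(\mu)/\mu$. For $t=j/(c_1-v)$ and $x_1=c_1t$, Lemma \ref{llin}(b) gives $\ln u(t,x)\ge(k(\mu)-\mu c_1)t-o(t)$, which contradicts $u\le1$. Hence
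\begin{equation}\label{mass}
M(j\mathbf e)\le e^{-\lambda j+o(j)}\qquad\hbox{as }j\to\infty.
\end{equation}
This proves (C) if $c=c^*$.

Let $c>c^*$ and suppose that (C) fails. Then there are $h>0$ and a sequence $R\to\infty$ along which $\int_{x_1>R}u_0\,dx\le e^{-\lambda(1+3h)R}$. Put
\[
\tau:=\frac{(1+h)R}{c-k'(\lambda)},\qquad z(t,x):=\int p(t,x,y)u_0(y)\,dy.
\]
For $x_1\ge c\tau$, split the integral $z(\tau,x)$ at $y_1=R$ and $y_1=(1+2h)R$. On the three parts, from left to right, use (\ref{cher}) with $\mu=\lambda+\theta$, $\lambda$ and $\lambda-\theta$. The middle part is at most $Ce^{-\lambda hR}$. Since
\[
\big(k(\lambda\pm\theta)-c(\lambda\pm\theta)\big)\tau=\mp\theta(1+h)R+O(\theta^2R),
\]
(\ref{mass}) bounds each of the other two by $\exp(-\theta hR+C\theta^2R+o(R))$. Taking $\theta$ small, we find $\beta>0$ such that $z(\tau,x)\le e^{-2\beta\tau}$ for $x_1\ge c\tau$ and large $R$ in the sequence.

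Fix $c'\in(c^*,c)$, then $\mu>\lambda_{c'}$ with $k(\mu)<c\mu$, and $\nu\in(0,\beta)$ with $k(\mu)+\nu\le c\mu$. Let $\delta>0$. From some time on, $\partial_tu\le Lu+(r+\nu)u$ on $\{x_1\ge(c+\delta)t\}$. Compare $u$ on this set with the supersolution $Ce^{\nu t}z+Ce^{-\mu(x_1-(c+\delta)t)}\varphi_\mu$. We get
\begin{equation}\label{hole}
u(\tau,x)\le Ce^{-\beta\tau}+Ce^{-\mu(x_1-(c+\delta)\tau)}\qquad\hbox{for }x_1\ge(c+\delta)\tau.
\end{equation}
Let $W(t,x)=U_{c'}(t-\tau+(c+2\delta)\tau/c',x)$. By (\ref{tail}),
\[
W(\tau,x)\ge C^{-1}\min\big\{1,\ e^{-\mu(x_1-(c+2\delta)\tau)}\big\}.
\]
Together with (\ref{hole}) and (B), this gives $u(\tau,x)\le W(\tau,x)+Ce^{-\beta\tau}$ for $x_1\ge(c+\delta)\tau$. On the region $\{\tau/2\le t\le\tau,\ x_1\le(c+\delta)t\}$ we have $W\ge1-\eta$, and $u$ is small on the lateral boundary, so (\ref{damp}) applies. Altogether, for large $R$,
\[
u(\tau,\cdot)\le W(\tau,\cdot)+e^{-\kappa\tau}\quad\hbox{on }\Omega,\qquad\kappa:=\min(\beta,\gamma)/3.
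\]
With $\omega=\kappa/(2\Lambda)$ it follows that $u\le W+e^{-\kappa\tau/2}$ at time $(1+\omega)\tau$. At that time the transition of $W$ is located at $x_1=(c+2\delta+c'\omega)\tau$. Since $\omega$ does not depend on $\delta$, we may choose $2\delta<(c-c')\omega$, and this contradicts (B).
\end{pf}

\begin{lemma}\label{lCB}
Assume (C). Then (B) holds, and for all $\mu\in(0,\lambda)$ and $c_1>c$ there is $C$ with
\begin{equation}\label{up}
u(t,x)\le Ce^{-\mu(x_1-c_1t)}\qquad(t\ge1,\ x\in\Omega).
\end{equation}
If $c>c^*$, then for all $0<\delta<K$, uniformly for $\delta t\le x_1-ct\le Kt$,
\begin{equation}\label{exact}
\ln u(t,x)=-\lambda(x_1-ct)+o(t).
\end{equation}
\end{lemma}

\begin{pf}
We use barriers of the type introduced in \cite{FM}. Choose $c'\in(c,c_1)$ and $\mu_1$ with $\mu<\lambda_{c'}<\mu_1<\lambda$, and put $\nu=c_1/c'>1$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Consider
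\[
\bar u(t,x):=U_{c'}(\nu t+s,x)+b\,\chi(\zeta),\qquad\zeta:=x_1-c'(\nu t+s).
\]
This is a supersolution where $\zeta\ge1$. It is also one where $\zeta$ is very negative, because $f$ is nonincreasing on $[1-\eta,\infty)$. In the remaining bounded range of $\zeta$, the term $(\nu-1)\partial_tU_{c'}$ is bounded below and the error terms are $O(b)$. So $\bar u$ is a supersolution for some $b>0$ independent of $s$.

By (C) and (\ref{cher}), $u(1,x)\le Ce^{-\mu_1x_1}$. Since $\bar u\ge1$ for very negative $\zeta$, (\ref{tail}) shows that $u(1,\cdot)\le\bar u(1,\cdot)$ for large $s$. Then $u\le\bar u$ for $t\ge1$, and (\ref{tail}) gives (\ref{up}). In particular (\ref{ahead}) holds exponentially fast.

As $u_0$ is front-like, (\ref{gauss}) shows that $u(1,\cdot)$ is bounded away from $0$ on each set $\{x_1\le R\}$. By Lemma \ref{lgrow}, $u\to1$ uniformly on each such set.

Let $c=c^*$. For $0<\nu<1$ and small $b>0$, the function $W_\varepsilon(\nu t+s,x)-b$ is a subsolution. This is checked as above, using that $f=0$ for negative arguments. At a time when $u\ge1-b$ on $\{x_1\le0\}$, it lies below $u$ if $s$ is sufficiently negative. Letting $b\to0$, $\nu\to1$ and $\varepsilon\to0$, we obtain (B) from Lemma \ref{lliou}(c).

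Let $c>c^*$. By (C), for each $h>0$ the integral of $u_0$ over $\{R<x_1<(1+h)R\}$ is $e^{-\lambda R+o(R)}$. So for every large $R$ there is $y$ with $y_1=R+o(R)$ and $M(y)\ge e^{-\lambda R-o(R)}$. Take $R=x_1-k'(\lambda)t$. Lemma \ref{llin}(b) gives the lower bound in (\ref{exact}), and (\ref{up}) gives the upper bound.

In particular $u(t,x)\ge e^{-2\lambda\delta t}$ when $x_1=(c+\delta)t$ is large. By Lemma \ref{lgrow} this value doubles in each time $H$ until it reaches $1/2$. Hence, for any $\theta\in(0,1/2)$ and large $x_1$, we have $u(t',x)\ge1-\theta$ for all $t'\ge(1+C\delta)x_1/c+H_0(\theta)$, with $C$ independent of $\delta$ and $\theta$. This proves (B).
\end{pf}

The bounds (\ref{up}) and (\ref{exact}) are only logarithmic. The next Lemma turns them into estimates on ratios.

\begin{lemma}\label{lratio}
Assume (C).
\begin{description}
\item[(a)] For every $\mu\in(0,\lambda)$ there is $\beta>0$ such that, for each $\delta>0$ and all large $t$,
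\[
u(t,x-\mathbf e)\ge e^\mu u(t,x)\qquad\hbox{whenever }x_1\ge(c+\delta)t\hbox{ and }u(t,x)\ge e^{-\beta t}.
\]
\item[(b)] If $c>c^*$ and $0<\delta<K$, then $u(t,x-\mathbf e)/u(t,x)\to e^\lambda$ as $t\to\infty$, uniformly for $\delta t\le x_1-ct\le Kt$.
\end{description}
\end{lemma}

\begin{pf}
We argue along a sequence $(t,x)$ with $t\to\infty$, $x_1\ge(c+\delta)t$ and $u(t,x)\ge e^{-K_1t}$ for some $K_1$, and we pass to subsequences freely. By (\ref{up}), $x_1=O(t)$, and
\begin{equation}\label{up2}
\ln u(s,y)\le-\lambda(y_1-cs)+o(t)\qquad\hbox{for }1\le s\le t,\ y_1=O(t).
\end{equation}
Take $\omega$ from Lemma \ref{llin}(a) for the constants $\delta/2$ and $K_1+k(0)+1$. Fix an integer $N\ge1/\omega$ and put $\ell=t/(2N)$. Call a sequence of points $(s,z)$ admissible if $s=t-i\ell$ for some $0\le i<N$ and
\[
z_1\ge cs+\delta t-o(t),\qquad\ln u(s,z)\ge-K_1t-k(0)(t-s)-o(t).
\]
The sequence $(t,x)$ is admissible. At admissible points the additive error in Lemma \ref{llin}(a) is negligible, so that
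\begin{equation}\label{step}
u(s,z)=(1+o(1))\int_{|z_1-y_1|\le\delta t/2}p(\ell,z,y)\,u(s-\ell,y)\,dy.
\end{equation}
We say that $y$ is a predecessor of $(s,z)$ with velocity $v$ if
\[
(z_1-y_1)/\ell\to v\qquad\hbox{and}\qquad u(s,z)\le e^{-\ell I(v)+o(t)}u(s-\ell,y).
\]
The domain of integration in (\ref{step}) has volume $O(t)$. So by Lemma \ref{lker}, any part of it whose share of the integral does not tend to $0$ contains a predecessor along a subsequence.

Suppose that $y$ is a predecessor with velocity $v\le c$, and that $s-\ell>t/2$. Since $I\ge-k(0)$, the sequence $(s-\ell,y)$ is admissible, and it has a predecessor $y'$ with some velocity $v'$. Use (\ref{har}) at $(s-2\ell,y')$, and then Lemmas \ref{llin}(a) and \ref{lker} over a time $2\ell-1$. We obtain
\[
e^{-2\ell I((v+v')/2)-o(t)}\le\frac{u(s,z)}{u(s-2\ell,y')}\le e^{-\ell I(v)-\ell I(v')+o(t)}.
\]
By the strict convexity of $I$, $v'=v$. Consequently, if $(t,x)$ has a predecessor with velocity $v\le c$, we can go back to time $t/2$ with that same velocity. Using (\ref{up2}) at time $t/2$ we get
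\begin{equation}\label{cost}
\ln u(t,x)\le-\lambda(x_1-ct)-\tfrac t2J(v)+o(t),\qquad J(v):=I(v)-\lambda v+k(\lambda).
\end{equation}
The function $J\ge0$ is convex and vanishes only at $k'(\lambda)$.

For (a), fix $v_1$ with $k'(\mu)<v_1<k'(\lambda)\le c$, and let $\beta=K_1=J(v_1)/3$. By (\ref{cost}), $(t,x)$ has no predecessor with velocity $v\le v_1$. Hence all but a vanishing share of (\ref{step}) at $(t,x)$ comes from the points with $x_1-y_1>v_1\ell$. For these, Lemma \ref{lker} gives $p(\ell,x-\mathbf e,y)\ge(e^{I'(v_1)}-o(1))\,p(\ell,x,y)$. Applying Lemma \ref{llin}(a) at $x-\mathbf e$, we find
\[
\liminf u(t,x-\mathbf e)/u(t,x)\ge e^{I'(v_1)}>e^\mu.
\]

For (b), (\ref{exact}) at $(t,x)$ and (\ref{up2}) at time $t-\ell$ show that every predecessor of $(t,x)$ has $J(v)\le0$. So (\ref{step}) concentrates near the velocity $k'(\lambda)$. The same argument gives $\liminf u(t,x\mp\mathbf e)/u(t,x)\ge e^{\pm\lambda}$ for both signs. Using this at $x$ and at $x-\mathbf e$ proves (b).
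\end{pf}

By (\ref{tail}), a front $W$ of speed $c'>c^*$ satisfies (C) with $c'$ in place of $c$. So part (b) and the $c'$-periodicity give
\begin{equation}\label{fratio}
W(t,x-\mathbf e)/W(t,x)\to e^{\lambda_{c'}}\qquad\hbox{uniformly as }x_1-c't\to+\infty.
\end{equation}

We can now show that $u$ becomes coarsely steeper than the faster fronts, and that the slower ones become coarsely steeper than $u$. If a front of a different speed meets $u$ at a large time $t_n$, then at time $(1-\omega)t_n$ the two can only cross far ahead, where the ratio estimates apply.

\begin{lemma}\label{lsteep}
Assume (C). Let $t_n\to\infty$, let $j_n$ be integers with $j_n/t_n\to c$, and put $u_n(t,x):=u(t_n+t,x+j_n\mathbf e)$. Then for every $t\in\R$:
\begin{description}
\item[(a)] $\limsup_nD(u_n,W;t)\le0$ if $W$ is a front of speed $c'>c$;
\item[(b)] $\limsup_nD(W,u_n;t)\le0$ if $W$ is a front of speed $c'\in(c^*,c)$, or an ignition front.
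\end{description}
\end{lemma}

\begin{pf}
In all cases let $c'$ be the speed of $W$ and $W_n(t,x):=W(t-t_n,x-j_n\mathbf e)$. The moving coordinate of $W_n$ is
\begin{equation}\label{xin}
\xi_n:=x_1-j_n-c'(t-t_n)=x_1-ct+(c'-c)(t_n-t)+o(t_n).
\end{equation}
If $W$ is a front, fix $\mu$ strictly between $\lambda$ and $\lambda_{c'}$. Choose $0<\kappa<\gamma/4$. In case (a) we also require $\kappa<\beta/2$, with $\beta$ from Lemma \ref{lratio}(a). Put
\[
\omega:=\min\{1/2,\ \kappa/(2\Lambda)\},\qquad\tau:=(1-\omega)t_n,\qquad E:=e^{-\kappa t_n}.
\]
Then $E\ge C_0e^{-\gamma\tau}$ for large $n$, and $Ee^{\Lambda(t_n-\tau)}\to0$. By Lemma \ref{ltwo} it is enough to prove, for large $n$, that $D(u,W_n;\tau)\le E$ in case (a) and $D(W_n,u;\tau)\le E$ in case (b). For points with $x_1\le x_1'$ we write $x''=x'-i\mathbf e$, where the integer $i\ge0$ is chosen so that $x_1\le x_1''<x_1+1$.

(a) Suppose that there are points with $x_1\le x_1'$ and
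\begin{equation}\label{bad1}
W_n(\tau,x)>u(\tau+H,x)+E,\qquad u(\tau,x')>W_n(\tau+H,x')+E.
\end{equation}
Let $0<\delta<(c'-c)\omega/3$ be small. On the region $\{t_n/4\le t\le\tau,\ y_1\le ct-\delta t_n\}$ we have $u^H\ge1-\eta$ by (B), and $W_n\to0$ on its lateral boundary by (\ref{xin}). So (\ref{damp}) shows that $x_1>c\tau-\delta t_n$.

If $|x_1-c\tau|\le\delta t_n$, then (\ref{tail}) and (\ref{xin}) give $W_n(\tau,x)\le\exp(-\lambda_{c'}(c'-c)\omega t_n/2)$. On the other hand, $u\ge1/2$ at time $\tau-\delta t_n$ and position $c(\tau-\delta t_n)-\delta t_n$. Hence $u(\tau+H,x)\ge e^{-C\delta t_n}$ by (\ref{har}), with $C$ independent of $\delta$. We fix $\delta$ so small that this contradicts (\ref{bad1}).

Therefore $x_1>c\tau+\delta t_n$. Since $u(\tau,x')>E\ge e^{-\beta\tau}$, we can apply Lemma \ref{lratio}(a) $i$ times, starting from $x'$. Using then (\ref{bad1}), (\ref{fratio}) and Lemma \ref{lH}, we get
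\begin{align*}
u(\tau,x'')&\ge e^{\mu i}u(\tau,x')>e^{\mu i}W_n(\tau+H,x')\ge W_n(\tau+H,x'')\\
&\ge W_n(\tau,x)>u(\tau+H,x)+E\ge u(\tau,x''),
\end{align*}
which is absurd.

(b) Now $c'<c$, by Lemma \ref{lslide}(b) in the ignition case. Suppose that $x_1\le x_1'$ and
\begin{equation}\label{bad2}
u(\tau,x)>W_n(\tau+H,x)+E,\qquad W_n(\tau,x')>u(\tau+H,x')+E.
\end{equation}
Let $\delta=(c-c')\omega/2$. On $\{t_n/4\le t\le\tau,\ y_1\le ct+\delta t_n\}$ we have $W_n^H\ge1-\eta$ by (\ref{xin}), and $u\to0$ on the lateral boundary. So (\ref{damp}) shows that $x_1>c\tau+\delta t_n$. Hence
\begin{equation}\label{small}
W_n(\tau+H,x)<u(\tau,x)\to0.
\end{equation}
If $W$ is an ignition front with parameter $\varepsilon$, then $W_n(\tau,x'')=W_n(\tau+i/c',x')>0$. Lemma \ref{lgrow} gives $W_n(\tau+H,x)\ge\varepsilon$, contrary to (\ref{small}).

If $W$ is a front, (\ref{small}) shows that $\xi_n\to\infty$ at $(\tau,x)$. Also $x_1'=O(t_n)$, by (\ref{tail}) and $W_n(\tau,x')>E$. So (\ref{fratio}) and Lemma \ref{lratio}(b) apply between $x''$ and $x'$. With (\ref{bad2}) and Lemma \ref{lH} they give
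\begin{align*}
W_n(\tau,x'')&\ge e^{\mu i}W_n(\tau,x')>e^{\mu i}u(\tau+H,x')\ge u(\tau+H,x'')\\
&\ge u(\tau,x)-E>W_n(\tau+H,x)\ge W_n(\tau,x''),
\end{align*}
which is again absurd.
\end{pf}

\noindent{\bf Proof of the Theorem}

Write $U=U_c$. By Lemmas \ref{lBC} and \ref{lCB}, (B) and (C) are equivalent.

Assume (A). By the continuous dependence on the data in the uniform norm,
\[
\sup_{0\le s\le1}\|U(m(t+s),\cdot)-U(m(t)+s,\cdot)\|_\infty\to0.
\]
Since $\partial_tU$ is positive and $c$-periodic, $\|U(a,\cdot)-U(b,\cdot)\|_\infty\ge C^{-1}\min(|a-b|,1)$ for all $a,b$. So $m(t+s)-m(t)\to s$ uniformly in $s\in[0,1]$. Hence $m(t)/t\to1$, and (B) follows.

Assume now (B) and (C), and let $t_n\to\infty$. By (B), for large $n$ there are integers $j_n$ with $u(t_n,j_n\mathbf e)\ge1/2\ge u(t_n,(j_n+1)\mathbf e)$, and $j_n/t_n\to c$. Along a subsequence, the functions $u_n$ of Lemma \ref{lsteep} converge locally uniformly to an entire solution $v$. By the strong maximum principle, $0<v<1$.

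The inequalities of Lemma \ref{lsteep} pass to the limit and hold for $v$. Let $s\in\R$. By Lemma \ref{lliou}(c), $U^s$ is a limit of faster fronts. It is also a limit of fronts with speeds in $(c^*,c)$ if $c>c^*$, and of ignition fronts if $c=c^*$. The constant $H$ is the same for all of them. Hence $D(v,U^s;t)\le0$ and $D(U^s,v;t)\le0$ for all $s,t$. These two inequalities together cover both orders of $x_1$ and $x_1'$. Thus, for every $s$ and $t$,
\[
U^s(t,\cdot)\le v(t+H,\cdot)\ \hbox{ on }\Omega\qquad\hbox{or}\qquad v(t,\cdot)\le U^s(t+H,\cdot)\ \hbox{ on }\Omega.
\]
For fixed $t$ each alternative defines a closed set of values of $s$. Neither set is all of $\R$, because $0<v<1$. Since $\R$ is connected, both alternatives hold for some $s=s(t)$. By comparison,
\[
U^{s(t)-H}\le v\le U^{s(t)+H}\qquad\hbox{on }[t+H,\infty)\times\Omega.
\]
Evaluating at the origin shows that $s(t)$ stays bounded as $t\to-\infty$. So $U^{-K}\le v\le U^K$ on $\R\times\Omega$ for some $K$, and Lemma \ref{lliou}(b) gives $v=U^\sigma$ for some $\sigma$.

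It remains to see that $u_n(0,\cdot)\to U(\sigma,\cdot)$ uniformly on $\Omega$. Let $W_1,W_2$ be two fronts of a speed $c'>c$, shifted so that $W_1(0,0)>v(H,0)$ and $W_2(0,0)<v(-H,0)$. Apply Lemma \ref{lsteep}(a) to $W_1$ with $t=0$ and $x=0$, and to $W_2$ with $t=-H$ and $x'=0$. We obtain, with errors uniform in $y$,
\[
u_n(0,y)\le W_1(H,y)+o(1)\ \hbox{ for }y_1\ge0,\qquad u_n(0,y)\ge W_2(-H,y)-o(1)\ \hbox{ for }y_1\le0.
\]
These bounds control both ends of $\Omega$, so the convergence is uniform. In other words,
\[
\|u(t_n,\cdot)-U(\sigma+j_n/c,\cdot)\|_\infty\to0.
\]
Every sequence of times tending to infinity has such a subsequence. Therefore $\inf_m\|u(t,\cdot)-U(m,\cdot)\|_\infty\to0$, which is (A).\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and J. Clutterbuck. Lipschitz bounds for solutions of quasilinear parabolic equations in one space variable. {\it J. Differential Equations} 246 (2009).

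\bibitem{Ar} D. G. Aronson. Non-negative solutions of linear parabolic equations. {\it Ann. Scuola Norm. Sup. Pisa} 22 (1968).

\bibitem{AW} D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. {\it Adv. Math.} 30 (1978).

\bibitem{BMR} M. Bages, P. Martinez and J.-M. Roquejoffre. How travelling waves attract the solutions of KPP-type equations. {\it Trans. Amer. Math. Soc.} 364 (2012).

\bibitem{BH} H. Berestycki and F. Hamel. Front propagation in periodic excitable media. {\it Comm. Pure Appl. Math.} 55 (2002).

\bibitem{BH2} H. Berestycki and F. Hamel. Generalized travelling waves for reaction-diffusion equations. {\it Contemp. Math.} 446 (2007).

\bibitem{BN} H. Berestycki and L. Nirenberg. Travelling fronts in cylinders. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 9 (1992).

\bibitem{BPT} J. Berestycki, S. Penington and O. Tough. Convergence and front position for an FKPP-type free boundary problem. arXiv:2511.23457.

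\bibitem{Br} M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. {\it Mem. Amer. Math. Soc.} 44 (1983), no. 285.

\bibitem{DGM} A. Ducrot, T. Giletti and H. Matano. Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations. {\it Trans. Amer. Math. Soc.} 366 (2014).

\bibitem{FM} P. C. Fife and J. B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. {\it Arch. Rational Mech. Anal.} 65 (1977).

\bibitem{Fr} M. Freidlin. {\it Functional Integration and Partial Differential Equations.} Princeton University Press, 1985.

\bibitem{Gi} T. Giletti. Convergence to pulsating traveling waves with minimal speed in some KPP heterogeneous problems. arXiv:1304.0832.

\bibitem{Gu} H. Guo. Pushed fronts of monostable reaction-diffusion-advection equations. arXiv:2108.06546.

\bibitem{HaR} K. P. Hadeler and F. Rothe. Travelling fronts in nonlinear diffusion equations. {\it J. Math. Biol.} 2 (1975).

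\bibitem{Ha} F. Hamel. Qualitative properties of monostable pulsating fronts: exponential decay and monotonicity. {\it J. Math. Pures Appl.} 89 (2008).

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik. The logarithmic delay of KPP fronts in a periodic medium. {\it J. Eur. Math. Soc.} 18 (2016).

\bibitem{HR} F. Hamel and L. Roques. Uniqueness and stability properties of monostable pulsating fronts. {\it J. Eur. Math. Soc.} 13 (2011).

\bibitem{KO} J. F. C. Kingman and S. Orey. Ratio limit theorems for Markov chains. {\it Proc. Amer. Math. Soc.} 15 (1964).

\bibitem{KPP} A. N. Kolmogorov, I. G. Petrovsky and N. S. Piskunov. \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique. {\it Bull. Univ. \'Etat Moscou} A1 (1937).

\bibitem{La} K.-S. Lau. On the nonlinear diffusion equation of Kolmogorov, Petrovsky, and Piscounov. {\it J. Differential Equations} 59 (1985).

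\bibitem{Roq} J.-M. Roquejoffre. Eventual monotonicity and convergence to travelling fronts for the solutions of parabolic equations in cylinders. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997).

\bibitem{Ro} F. Rothe. Convergence to pushed fronts. {\it Rocky Mountain J. Math.} 11 (1981).

\bibitem{Uc} K. Uchiyama. The behavior of solutions of some non-linear diffusion equations for large time. {\it J. Math. Kyoto Univ.} 18 (1978).

\end{thebibliography}

\end{document}
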